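\documentclass[10pt, leqno]{article}
\usepackage{amsmath, amssymb}
\newenvironment{proof}{\noindent {\bf Proof:}}{$\Box$ \vspace{2 ex}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\Nb}{\overline{N}}
\newcommand{\Disc}{\operatorname{Disc}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pow}{\operatorname{pow}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
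\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Spin}{\operatorname{Spin}}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}

\title{Bilinear estimates and the parity problem for discriminants of cubic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Taniguchi and Thorne used a level of distribution to produce many cubic fields whose discriminants have at most three prime factors. No estimate of that kind can tell an odd number of prime factors from an even number.

We prove a {\itshape bilinear} estimate which can. It follows that, for all but finitely many fundamental discriminants $n$, there are infinitely many primes $p$ such that $np$ is the discriminant of a cubic field. We also count asymptotically the cubic fields whose discriminant is a product of exactly $r$ distinct primes, for each $r\geq2$, and we show that the M\"obius function has mean zero on cubic discriminants.
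\end{abstract}

Our aim is to pass the parity barrier of sieve theory for discriminants of cubic fields. We prove the following, unconditionally:

\begin{theorem}\label{thm:np}
There is an absolute constant $C$ such that, for every fundamental discriminant $n$ with at most $C$ exceptions, $np$ is the discriminant of a cubic field for infinitely many primes $p$. These $p$ have positive upper density in the primes.
\end{theorem}

\begin{theorem}\label{thm:rel}
With at most $C$ exceptions, every quadratic field has infinitely many cubic extensions whose relative discriminant is a prime ideal.
\end{theorem}

For a fundamental discriminant $D$, let $N(D)$ be the number of cubic fields of discriminant $D$. The $3$-torsion in the class group of $\Q(\sqrt D)$ has order $h_3(D)=2N(D)+1$. Put $\Nb(D)=\frac16$ for $D>0$ and $\Nb(D)=\frac12$ for $D<0$. These are the mean values of $N(D)$ found by Davenport and Heilbronn \cite{DH}.

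\begin{theorem}\label{thm:exact}
Fix $r\geq2$. The number of cubic fields whose discriminant is squarefree, is at most $X$ in absolute value, and has exactly $r$ prime factors is
\[
\Big(\frac13+o(1)\Big)\frac{X(\log\log X)^{r-1}}{(r-1)!\,\log X}.
\]
The average of $h_3$ over imaginary (respectively real) quadratic fields with exactly $r$ ramified primes is $2$ (respectively $\frac43$).
\end{theorem}

\begin{theorem}\label{thm:mob}
As $K$ ranges over cubic fields,
$\sum_{|\Disc K|\leq X}\mu(|\Disc K|)=o(X)$.
More generally, if $g$ is multiplicative and $|g|\leq1$, or if $g$ is the characteristic function of the $X^{\alpha}$-smooth integers for a fixed $\alpha>0$, then
\[
\sum_{0<\pm D\leq X}g(|D|)\big(N(D)-\Nb(D)\big)=o(X),
\]
the sum being over fundamental discriminants.
\end{theorem}

Belabas and Fouvry \cite{BF} found $\gg X/\log X$ cubic fields with squarefree discriminant having at most seven prime factors. Taniguchi and Thorne \cite{TT} replaced seven by three, by proving a level of distribution $\frac12$; see also \cite{BTT}. Such information is consistent with every cubic discriminant having an even number of prime factors, so it cannot give any of our theorems. Byeon and Lee \cite{BL} used a Goldbach-type argument to construct infinitely many imaginary quadratic fields with two ramified primes and class number divisible by $3$. Their family is sparse, and both primes vary in it. Merikoski \cite{Mer} found primes of the form $4A^3+27B^2$, assuming a conjecture on Hecke eigenvalues along binary cubic forms.

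All four theorems follow from a bilinear (`Type II') estimate for $N(nm)$, with arbitrary coefficients and $n$ up to a small power of $m$. This is Theorem \ref{thm:bil}. Its proof has four steps.

\begin{enumerate}
\item
As in the criterion of Daboussi and K\'atai \cite{Katai}, the Cauchy--Schwarz inequality reduces matters to an upper bound for $\sum_mN(n_1m)N(n_2m)$, with the correct leading constant. So we must count pairs of binary cubic forms with $n_2\Disc f_1=n_1\Disc f_2$. This is a quartic equation in only eight variables.

\item
We fix the leading coefficient $a$ of $f_1$, and parametrize the solutions by pairs of $3\times3$ matrices $(u,v)$ for which $(xu+yv)^3$ is scalar. The underlying algebra is that of the Clifford algebra of a binary cubic form, due to Heerema and Haile \cite{Haile}.

\item
The condition on $(u,v)$ says that they span an isotropic plane for a quadratic form in eight variables. Its symmetry group $\SO_8$ is much larger than the group of conjugations. Our count is an integral over an orbit of the smaller group, and as $a\to\infty$ this orbit equidistributes in an orbit of $\SO_8$. For this we use a theorem of Einsiedler, Margulis and Venkatesh \cite{EMV}.

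\item
The integrand is unbounded, so that, as in \cite{EMM}, the cusp needs a separate argument. We show that a point high in the cusp yields a solution of the same quartic equation with smaller discriminant. This permits an induction.
\end{enumerate}

\medskip
{\itshape Organization of this paper.}
Section \ref{sec:alg} describes the parametrization. In Section \ref{sec:bil} we state the bilinear estimate and reduce it to a correlation bound, Proposition \ref{prop:corr}. Sections \ref{sec:cusp} and \ref{sec:ind} treat the cusp, and Section \ref{sec:equi} treats equidistribution. We prove Proposition \ref{prop:corr} in Section \ref{sec:corr}, and deduce Theorems \ref{thm:np}--\ref{thm:mob} in Section \ref{sec:end}.

\medskip
{\itshape Remark.}
We cannot show that $n=1$ is not one of the exceptions in Theorem \ref{thm:np}. So the existence of infinitely many cubic fields of prime discriminant over $\Q$ itself remains open. Our range of $n$ comes from \cite{EMV}, and it is too short to be used in a prime-detecting sieve.

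\medskip
{\itshape Notation.}
We count $1$ as a fundamental discriminant, with $h_3(1)=1$. We write $\pow(n)$ for the powerful part of $n$. For a binary cubic form $f=ax^3+bx^2y+cxy^2+dy^3$ put
\[
P=b^2-3ac,\qquad U=2b^3-9abc+27a^2d,\qquad\text{so that}\quad 4P^3-U^2=27a^2\Disc f.
\]
The forms $f_\sigma=f(x+\sigma y,y)$ are the {\itshape shears} of $f$, and we write $f\sim f_\sigma$. For $a\neq0$, the triple $(a,P,U)$ determines $f$ up to shear.

The {\itshape forms of} a cubic field $K$ are the members of the $\GL_2(\Z)$-orbit attached to its maximal order. If $\Disc K$ is fundamental then $K$ has no nontrivial automorphism. Hence two forms of $K$ which differ by a rational shear differ by an integral one.

A nondegenerate real form equals $|\Disc f|^{1/4}f_0\circ h$, where $h\in\SL_2(\R)$ and $f_0$ is one of two fixed forms. The lattice $h\Z^2$, taken up to the finite symmetry group of $f_0$, is the {\itshape shape} of $f$.

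\section{Pairs of $3\times3$ matrices and their essential properties}\label{sec:alg}

Fix a nonsquare $\kappa\in\Q^\times$. Let $\theta^2=-\kappa/3$ and $k=\Q(\theta)$. For a nonzero integer $a$, let $\fh=\fh_a$ be the $\Q$-vector space of matrices
\[
\begin{pmatrix}-2\zeta& a^{-1}\theta\,(\bar c\wedge\cdot\,)\\ c&\zeta+\theta S\end{pmatrix},
\qquad c=c_1+a\theta c_2,\quad \bar c=c_1-a\theta c_2,
\]
with $\zeta\in\Q$, $S\in\mathfrak{sl}_2(\Q)$ and $c_1,c_2\in\Q^2$. Here $\wedge$ is the determinant of two column vectors. Let $\Lambda_0\subset\fh$ be the lattice on which these eight coordinates are integers.

If $k=\Q$, then $\fh=\mathfrak{sl}_3(\Q)$ and we put $H=\mathrm{PGL}_3$. Otherwise $\fh$ consists of the traceless self-adjoint operators for the Hermitian form $\bar\xi_0\xi_0'+a^{-1}\theta\,\bar\xi\wedge\xi'$ on $k\oplus k^2$, and $H$ is the projective unitary group of this form. In both cases $H$ acts on $\fh$ by conjugation. We need the following facts.

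\begin{enumerate}
\item ({\itshape The invariant forms.}) Direct calculation gives
\begin{equation}\label{eq:q}
q(u):=\tfrac12\tr u^2=3\zeta^2-\theta^2\det S+2\theta^2c_1\wedge c_2,
\qquad
a\det u\equiv\theta^2c_1\wedge Sc_1\pmod a.
\end{equation}
The congruence is between integral polynomials in $a$, $\theta^2$ and the coordinates. The form $q$ does not depend on $a$. It has Witt index $3$ over $\Q$, because $\kappa$ is not a square.

\item ({\itshape The commutator.}) Let $u,v\in\Lambda_0$ and $\beta=\theta^2c_1(u)\wedge c_1(v)$. The identity $c\,(c'\wedge\cdot)-c'(c\wedge\cdot)=-(c\wedge c')I$ shows that
\begin{equation}\label{eq:comm}
\diag(a,1,1)\,\big(\theta[u,v]+\beta/a\big)\in M_3(\Z[\theta]).
\end{equation}
In particular $a\theta[u,v]$ has eigenvalues $2\beta,-\beta,-\beta$ modulo $a$.

\item ({\itshape Two cubic forms.}) Let $\cZ$ be the variety of $\bu=(u,v)\in\fh^2$ with $q(u)=q(v)=\tr(uv)=0$. Put
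\[
g(x,y)=\det(xu+yv),\qquad \chi(x,y)=\det(x+y\theta[u,v]).
\]
By Cayley--Hamilton, $(xu+yv)^3=g(x,y)$. A reducible pair has a subquotient of dimension one. So $(u,v)$ is absolutely irreducible unless $g$ is the cube of a linear form. The same holds modulo any prime $p\geq5$.

\item ({\itshape A symmetry.}) Suppose that $q(u)=0$ and $\gamma=\det u\neq0$. Let $\cW\cong u^\perp/u$ be the orthogonal complement of $u$ and $u^{-1}$ in $\fh$. It has dimension $6$ and Witt index $2$. Conjugation by $u$ acts on $\cW\otimes\overline\Q$ by primitive cube roots of unity. Hence
\[
\iota e:=\theta(u^{-1}eu-ueu^{-1})=u^{-1}\big(u^{-1}\theta[u,e]\big)u
\]
defines an endomorphism of $\cW$ with $\iota^2=\kappa$ and $q(\iota e)=-\kappa q(e)$. We write
\[
(u_1,e_1)=(u^{-1},\iota e),\qquad (u_2,e_2)=(u,e).
\]
The second expression for $\iota e$, applied to both of these pairs, gives
\begin{equation}\label{eq:sym}
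\begin{split}
\gamma\det(xu_1+ye_1)&=\det(x+y\theta[u_2,e_2]),\\
\gamma^{-1}\det(xu_2+ye_2)&=\det(x-y\kappa^{-1}\theta[u_1,e_1]).
\end{split}
\end{equation}
\end{enumerate}

\begin{lemma}\label{lem:inv}
Consider pairs $\bu\in\cZ$ with $g\neq0$, in characteristic zero.

(a) We have $\Disc\chi=\kappa^3\Disc g$. Over an algebraically closed field, every $g\neq0$ and every monic $\chi$ without $x^2y$ term satisfying this equation arise from some $\bu$.

(b) The forms $g,\chi$ determine an absolutely irreducible $\bu$ up to conjugacy. If $g=\gamma x^3$ and $\chi=x^3$, then $\bu$ is not absolutely irreducible.

(c) Over a local field $F$, suppose that $(\det u)^{-1}$, the coefficients of $g$, and those of the characteristic polynomial of $[u,v]$ have absolute value at most $R$. Then $u$ and $v$ have operator norm $\ll R^{O(1)}$ for some norm on $F^3$. The implied constant is $1$ in residue characteristic $\geq5$.
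\end{lemma}

\begin{proof}
After a change of basis of the pencil, we may assume that $\gamma=\det u\neq0$ and $v\in\cW$. Diagonalize $u$ as $\diag(\alpha_1,\alpha_2,\alpha_3)$, with $\alpha_i^3=\gamma$. Then $v$ has zero diagonal. Consider its cycle products
\[
d_1=v_{23}v_{32},\quad d_2=v_{31}v_{13},\quad d_3=v_{12}v_{21},\quad
d_+=v_{12}v_{23}v_{31},\quad d_-=v_{21}v_{32}v_{13}.
\]
They take exactly those values with $d_1+d_2+d_3=q(v)=0$ and $d_+d_-=d_1d_2d_3$. Write $d_i=\lambda\alpha_i+\mu\alpha_i^{-1}$, so that $d_1d_2d_3=\gamma\lambda^3+\mu^3/\gamma$. The map $\iota$ multiplies each entry of $v$ by $\pm\sqrt\kappa$, and so \eqref{eq:sym} gives
\begin{equation}\label{eq:cyc}
g=\gamma x^3-3\mu xy^2+(d_++d_-)y^3,\qquad
\chi=x^3+3\kappa\gamma\lambda xy^2+\kappa^{3/2}\gamma(d_+-d_-)y^3.
\end{equation}
Thus $\kappa^{-3}\Disc\chi-\Disc g=108\gamma^2(d_+d_--d_1d_2d_3)$, which proves (a).

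By \eqref{eq:cyc}, the forms $g$ and $\chi$ determine the cycle products. The pair is irreducible exactly when the directed graph of nonzero entries of $v$ is strongly connected. In that case the cycle products determine $v$ up to diagonal conjugation. This proves (b).

For (c), formula \eqref{eq:cyc} bounds the cycle products. If each cycle of length $l$ has product at most $R'^{\,l}$ in absolute value, then there are weights $r_i>0$ with $|v_{ij}|r_i/r_j\leq R'$. Restrict the norm $\max r_i|\xi_i|$ to $F^3$.
\end{proof}

Therefore $\bu\mapsto(g,\chi)$ is an $H$-torsor over the locus $\Disc g\neq0$.

\begin{lemma}\label{lem:lift}
Let $f_1,f_2$ be forms of cubic fields with fundamental discriminants. Suppose that $\Disc f_2=\kappa\Disc f_1$, and let $a=f_1(1,0)$. Then there is $\bu\in\cZ(\Q)$ with
\begin{equation}\label{eq:lift}
f_1\sim a\chi,\qquad f_2=\kappa ag.
\end{equation}
\end{lemma}

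\begin{proof}
By Lemma \ref{lem:inv}, the solutions form an $H$-torsor. Adjoint groups satisfy the Hasse principle \cite[Theorem 6.22]{PR}, so we may work locally. Twisting by the torsor gives a form of $\fh$ which does contain a solution $(u,v)$.

Over $\R$, the only possible nontrivial twist is the compact one. There $q$ is definite, so this does not occur. If $k\otimes\Q_p$ is a quadratic field, then $H^1(\Q_p,H)$ is trivial.

In the remaining case $\theta\in\Q_p$, and we must show that $u,v$ cannot lie in a division algebra. If they did, both $f_j$ would be irreducible over $\Q_p$. Since their discriminants are fundamental, both would define the unramified cubic extension. Their discriminants would then be unit squares, and $p\nmid a$. Thus $\kappa$ and $-3=\kappa/\theta^2$ would be squares, so $p\geq7$, and $g$ would be integral and separable modulo $p$. But then $u,v$ lie in the maximal order, whose residue field is commutative. Reducing $(xu+yv)^3=g$ gives a contradiction.
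\end{proof}

\section{Levels of distribution and the bilinear estimate}\label{sec:bil}

Let $\delta>0$ be a small absolute constant, to be chosen in Section \ref{sec:corr}. Fix a large $s$ and put $\eta=e^{-\delta s}$. Let $M$ be sufficiently large in terms of $s$, and let $M^{1/2s}\leq z\leq M^{1/s}$. Let $\cM$ be the set of fundamental discriminants $m$ of a given sign, with $M\leq|m|<2M$ and with no prime factor $\leq z$. Our main estimate is the following.

\begin{theorem}[The bilinear estimate]\label{thm:bil}
Let $\cN$ be a set of at least $\eta^{-3}$ fundamental discriminants $n$ which are $z$-smooth and satisfy $|n|\leq M^\delta$. Let $|\beta_n(m)|\leq1$, where $\beta_n(m)$ depends on $m$ only through the Kronecker symbols $(\frac mp)$ with $p\mid n$. Then
\[
\sum_{m\in\cM}\Big|\sum_{n\in\cN}\beta_n(m)\big(N(nm)-\Nb(nm)\big)\Big|\ll\eta^{1/2}|\cM||\cN|,
\]
with an absolute implied constant. The same holds with $\min(N,\eta^{-1})$ in place of $N$.
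\end{theorem}

We use three standard facts.

First, consider a sieve of bounded dimension by the primes up to $z$. The {\itshape fundamental lemma} \cite[Chapter 6]{ODC} supplies upper and lower bound weights $|\lambda_\ell|\leq1$, supported on $\ell\leq M^\delta$, whose main terms are correct up to a factor $1+O(\eta)$.

Second, the count of cubic fields of fundamental discriminant up to $X$, with prescribed completions at the primes dividing $Q$, has the expected main term and an error $O(X^{5/6}Q^3)$ \cite[Theorem 1.3]{BTT}. Also, $O(X/p^2)$ classes of irreducible forms have $|\Disc f|\leq X$ and $p^2\mid\Disc f$ \cite{DH}.

Third, the pushforward under $\Disc$ of Haar measure on forms over $\Z_p$ has constant density
\[
\varrho_p=|2|_p^{-1}(1-p^{-2})
\]
on the $p$-adic fundamental discriminants. Indeed, above each of them the $\SL_2(\Z_p)$-orbits have total mass $1$. The corresponding real density, on a fundamental domain for $\GL_2(\Z)$, is $\varrho_\infty=\zeta(2)\Nb/2$. Thus $\varrho_\infty\prod_p\varrho_p=\Nb$.

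\medskip
{\itshape Smoothing.}
Let $J=\lceil1/\delta\rceil$. Fix a compact set $\mathcal K$ of shapes whose complement has relative measure at most $\eta$. We choose a smooth function $\phi\geq0$ on nondegenerate real forms, homogeneous of degree $0$ and compactly supported modulo scaling, such that:
\begin{itemize}
\item $\sum_{\sigma\in\Z}\phi(f_\sigma)=\int_\R\phi(f_\sigma)\,d\sigma$;
\item $f(1,j)\neq0$ on the support of $\phi$, for $j=0,\dots,J$;
\item the sum of $\phi$ over any $\GL_2(\Z)$-orbit with trivial stabilizer and shape in $\mathcal K$ is at least $1$;
\item $\int_{0<\pm\Disc f<1}\phi\leq(1+\eta)\varrho_\infty$.
\end{itemize}
To construct it, take $\phi(f)=\phi_0(h(1,0))\rho(b/3a)$. Here $\phi_0$ has the symmetries of $f_0$ and is supported away from its zeros, and $\rho$ is supported far from $0$ with $\sum_{\sigma\in\Z}\rho(\cdot+\sigma)=1$. The last two properties hold for a large dilate of $\phi_0$, suitably normalized, because the primitive vectors of lattices in $\mathcal K$ equidistribute uniformly at large scales.

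Call a cubic field {\itshape good} if its shape lies in $\mathcal K$ and each of its forms with $\phi(f)\neq0$ satisfies
\begin{equation}\label{eq:good}
\pow(f(1,j))\leq M^{4\delta}\quad(0\leq j\leq J),\qquad p\nmid\gcd(a,b)\quad(p>z).
\end{equation}
Let $N^\flat(D)$ be the number of good fields of discriminant $D$.

A {\itshape class} $\cM'\subseteq\cM$ is defined by prescribing $(\frac mp)$ for the primes dividing a $z$-smooth integer of size at most $9M^{2\delta}$. For $p\leq z$, let $\cM_p\subseteq\Z_p^\times$ be the resulting local condition on $m$. For $p>z$, let $\cM_p=\Z_p\setminus p^2\Z_p$. Let $w$ be a smooth majorant of the interval defining $\cM$, with integral at most $(1+\eta)M$. Given $n$, define
\[
I(a)=\int\phi(f)\,w\Big(\frac{\Disc f}n\Big)\,db\,dc\,dd\ \cdot\prod_{p\leq z}\mu_p(a),
\]
where $\mu_p(a)$ is the measure of those $(b,c,d)\in\Z_p^3$ with $\Disc f\in n\cM_p$.

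\begin{lemma}\label{lem:first}
Let $n$ be a $z$-smooth fundamental discriminant with $|n|\leq3M^\delta$. Then, with $\Nb=\Nb(nm)$,
\begin{align}
\sum_{m\in\cM'}N(nm)&=(1+O(\eta))\Nb\,|\cM'|,\label{eq:first}\\
\sum_{m\in\cM}(N-N^\flat)(nm)&\ll\eta|\cM|,\label{eq:bad}\\
\sum_aI(a)&\leq(1+O(\eta))\Nb\,|\cM'|.\label{eq:Ia}
\end{align}
\end{lemma}

\begin{proof}
The three facts above give \eqref{eq:first}.

Integral forms in a bounded region dilated by $(|n|M)^{1/4}$ can be counted in residue classes to moduli $M^{O(\delta)}$ with a fixed power saving, whether or not $a$ is held fixed. So the fundamental lemma applies to both counts. Applying it once for each $a$, and once with $a$ varying, gives \eqref{eq:Ia}.

In the same way, at least $(1-O(\eta))\Nb|\cM|$ orbits of forms have shape in $\mathcal K$, have $\Disc f/n$ in the interval defining $\cM$, and satisfy the conditions defining $\cM$ at all $p\leq z$. We discard those which are reducible, have $p^2\mid\Disc f$ for some $p>z$, or violate \eqref{eq:good}. For $z<p\leq M^{2\delta}$, the conditions at $p$ have density $O(p^{-2})$, and the upper bound sieve shows that they remove $O_s(|\cM|/z)$ orbits in all. The remaining conditions remove $O_s(|n|M^{1-2\delta})$ orbits. Comparison with \eqref{eq:first} gives \eqref{eq:bad}.
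\end{proof}

Most of this paper is devoted to the following.

\begin{proposition}[The correlation bound]\label{prop:corr}
Let $n_1\neq n_2$ be $z$-smooth fundamental discriminants with $|n_j|\leq3M^\delta$. Put $\tau=3$ if $-3n_1n_2$ is a square, and $\tau=1$ otherwise. Then for each class $\cM'$,
\[
\sum_{m\in\cM'}N^\flat(n_1m)N^\flat(n_2m)\leq(\tau+O(\eta))\,\Nb(n_1m)\,\Nb(n_2m)\,|\cM'|.
\]
\end{proposition}

The number $\tau$ will appear as a Tamagawa number. It exceeds $1$ exactly when the two class groups are linked by Scholz's reflection theorem.

\medskip
{\itshape Deduction of Theorem \ref{thm:bil}.}
Let $N'=\min(N^\flat,\eta^{-1})$, and let $D^*$ be the discriminant of $\Q(\sqrt{-3D})$. Scholz's theorem gives $h_3(D)\leq3h_3(D^*)$, so $N(D^*)\geq N(D)/6$ when $N(D)\geq2$. Considering whether or not $N^\flat(D^*)\geq N(D^*)/2$, we find that
\[
(N^\flat-N')(D)\leq12\eta\,N^\flat(D)N^\flat(D^*)+12(N-N^\flat)(D^*).
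\]
Since $(nm)^*=n^*m$, Proposition \ref{prop:corr} and \eqref{eq:bad} give
\begin{equation}\label{eq:trunc}
\sum_{m\in\cM}(N-N')(nm)\ll\eta|\cM|.
\end{equation}
So it suffices to prove the theorem for $N'$. We may also assume that $0\leq\beta_n\leq1$.

Apply Cauchy--Schwarz and expand the square. We meet the sums
\[
\sum_{m\in\cM}\beta_{n_1}(m)\beta_{n_2}(m)\,(N'-\Nb)(n_1m)\,(N'-\Nb)(n_2m).
\]
If $n_2\in\{n_1,n_1^*\}$, this is $O(\eta^{-2}|\cM|)$. Otherwise split $\cM$ into classes on which $\beta_{n_1}\beta_{n_2}$ is constant. Then Proposition \ref{prop:corr}, \eqref{eq:first} and \eqref{eq:trunc} bound the sum above by $O(\eta|\cM|)$. The total is $O(\eta|\cN|^2|\cM|)$, as required. $\Box$

\section{Counting in the cusp}\label{sec:cusp}

{\itshape Assumptions.}
Let $T\geq B\geq2$ and $1\leq t\leq T$, and suppose that $\kappa$ has height at most $B$. Put
\[
X=T^4,\qquad A_1=Tt^{-3},\qquad A_2=Tt^3.
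\]
We write $x\lessapprox y$ for $x\ll_\epsilon B^{O(1)}T^\epsilon y$. For each $p\leq\infty$ we fix one completion $k_p$ of $k$, with ring of integers $\cO_p$ when $p$ is finite.

A {\itshape configuration} consists of the following data.
\begin{itemize}
\item Nonzero integers $a_1,a_2$ with $|a_1|\leq BA_1$, $A_2/B\leq|a_2|\leq BA_2$ and $\gcd(a_1,a_2)\leq B$, such that $\gamma=a_2/a_1$ is not a cube.
\item An element $u$ of some $\fh_a$ with $u^3=\gamma$. We put $j(p)=2$ if $|\gamma|_p<1$, and $j(p)=1$ otherwise. Thus $\det u_{j(p)}\in\Z_p$. We also put $u_\infty=B^{-1}t^2u_1$, so that $|\det u_\infty|\leq1$.
\item For each prime $p$, a lattice $\cL_p\subset k_p^3$ which is free of rank one over $\cO_p[u_{j(p)}]$, and is proportional to $\cO_p^3$ for almost all $p$.
\item A norm on $k_\infty^3$ having an orthonormal basis $\xi,u_\infty\xi,u_\infty^2\xi$.
\end{itemize}

Let $\Lambda$ be the lattice of $e\in\cW$ such that, for each $p$, some $e_{j(p)}+\sigma u_{j(p)}$ with $\sigma\in\Q_p$ preserves $\cL_p$. Let $\|e\|$ be the least operator norm of $e_1+\sigma u_\infty$, for $\sigma\in\R$. Since $q(e_j+\sigma u_j)=q(e_j)$,
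\begin{equation}\label{eq:qL}
q|_\Lambda\text{ has denominator at most }2B,\qquad |q(e)|\ll B\|e\|^2.
\end{equation}
When counting configurations we take the $\cL_p$ up to scalars, and the norm up to scalars and bounded distortion. This determines $\Lambda$, and determines $\|\cdot\|$ up to a bounded factor.

For isotropic $e\in\cW$ put
\[
\Pi(e)=\big(a_2\det(xu_1+ye_1),\ a_1\det(xu_2+ye_2)\big).
\]
This is a pair $(F_1,F_2)$ with leading coefficients $a_1,a_2$, and $\Disc F_1=\kappa^3\Disc F_2$. We call $e$ {\itshape degenerate} if these discriminants vanish. Since $k[u]$ is a cubic field, $u$ and any nonzero $e\in\cW$ generate $M_3(k)$.

A pair of forms, taken up to rational shears, is {\itshape represented} by a configuration if it equals $\Pi(v)$ for some nondegenerate isotropic $v$ with $\|v\|\leq B$ and $Qv\in\Lambda$, where $Q\leq B$ is a positive integer.

\begin{lemma}\label{lem:mult}
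Fix $a_1,a_2,u$, a nonzero isotropic $e\in\cW$, and $1\leq Y\leq T^{O(1)}$. Suppose that the shears of $\Pi(e)$ by $\sigma_1,\sigma_2\in\Q$ are integral forms $F_1,F_2$ with coefficients $T^{O(1)}$. Let $s_j$ be the powerful part of the content of $F_j$, and put
\[
\Theta=\min\bigg(\frac{A_1}{|a_1|},\ \Big(\frac{X}{Y^6|\Disc F_1|}\Big)^{5/12}\bigg).
\]
The number of configurations in which $\|e\|\leq1/Y$, and in which $e_{j(p)}+\sigma_{j(p)}u_{j(p)}$ preserves $\cL_p$ for all $p$, is $\lessapprox(s_1s_2\Theta)^{[k:\Q]}$.
\end{lemma}

\begin{proof}
There is a positive integer $R\leq T^{O(1)}$ such that $Ru$ and $Re$ preserve all the lattices in question. They have operator norm $T^{O(1)}$ for all the norms in question. Choose nine words of bounded length in $Ru,Re$ which form a basis of $M_3(k)$. Their Gram determinant $\Delta$ for the trace form is nonzero, and has height $T^{O(1)}$ by \eqref{eq:cyc}. So, up to scalars, any two choices of $\cL_p$ lie within a factor $\Delta^{O(1)}$ of one another, and any two norms lie within a factor $T^{O(1)}$. In particular $\cL_p$ is unique when $\Delta\in\cO_p^\times$.

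{\itshape Finite places.}
Write $j=j(p)$, $\tilde e=e_j+\sigma_ju_j$ and $g_p=\det(xu_j+y\tilde e)$. The content of $g_p$ divides that of $F_j$. For each $\cL_p$ there is $r$, in a fixed set of at most seven integers, with the following property: $\cL_p$ is free over $\cO_p[u']$, where $u'=u_j+r\tilde e$, and $\gamma'=\det u'$ has the valuation of the content of $g_p$, up to $O(1)$ when $p\leq5$. Indeed, for $p\geq7$ each of the two conditions excludes at most three classes $r\bmod p$. For $p\leq5$, take $r\in\{0,p,2p,3p\}$.

Fix $r$, and let $\cO'$ be the maximal order of $k_p[u']$. The group $k_p[u']^\times$ acts transitively on the free lattices. By the first paragraph, only $O((1+v_p(\Delta))^2)$ cosets of $k_p^\times\cO'^\times$ occur. Each gives $[\cO'^\times:\cO_p[u']^\times]\ll[\cO':\cO_p[u']]$ lattices. Since $u'^3=\gamma'$, this index is $\ll|\gamma'|_p^{-[k_p:\Q_p]}$. It equals $1$ if $p^2\nmid\gamma'$ and $p\neq3$ is unramified in $k$. By the divisor bound, the finite places contribute $\lessapprox(s_1s_2)^{[k:\Q]}$.

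{\itshape The infinite place.}
For some $\sigma\in\Z$, the operator $\tilde e=Ye_1+\sigma u_\infty$ has norm $O(1)$. Then the form $g_\sigma=\det(xu_\infty+y\tilde e)$ has size $|g_\sigma|\ll1$. Choose $u'=u_\infty+r\tilde e$, with $r$ one of four small constants, so that $|\det u'|\asymp|g_\sigma|$. Up to bounded distortion, the norm has orthonormal basis $\xi,u'\xi,u'^2\xi$.

The possible $\xi$ correspond to a set of measure $O(\log^2T)$ in $k_\infty[u']^\times/k_\infty^\times$. The elements $1+x_1u'+x_2u'^2$ with $x_1,x_2$ small cause bounded distortion, and they fill a set of measure $\gg|\det u'|^{[k_\infty:\R]}$. By packing, there are $\lessapprox|g_\sigma|^{-[k_\infty:\R]}$ norms for each $\sigma$.

It remains to show that $\sum_\sigma|g_\sigma|^{-1}\lessapprox\Theta$. The first two coefficients of $g_\sigma$ are $\det u_\infty$ and $3\sigma\det u_\infty$. This gives the bound $A_1/|a_1|$. Next, $D_0=|\Disc g_\sigma|$ equals $Y^6|\Disc F_1|/X$ up to a factor $B^{O(1)}$. We have $|g_\sigma|\gg D_0^{1/4}$. The last coefficient of $g_\sigma$ is a cubic polynomial in $\sigma$ of discriminant $\pm D_0$. So it is bounded only on at most three intervals, each of length $\ll D_0^{-1/6}$. The sum is therefore $\ll D_0^{-5/12}$.
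\end{proof}

\begin{proposition}\label{prop:cusp}
Suppose that $\nu\geq1$ satisfies
\begin{equation}\label{eq:nu}
\sum_{|D|\leq x}h_3(D)^2\ll x^\nu\qquad\text{for all }x\geq1.
\end{equation}
Let $Y_0$ exceed a sufficiently large power of $B$. Consider the pairs represented by some configuration for which $\Lambda$ has a nonzero vector of length at most $1/Y_0$.

(a) If $k=\Q$, their number is $\lessapprox t^2X^\nu Y_0^{-1/2}+X$.

(b) For any $k$, and $t=1$, the number of them with $|a_1|\geq T/B$ and $\pow(a_1),\pow(a_2)\leq B$ is $\lessapprox X^\nu Y_0^{-1/4}+X^{7/8}$.
\end{proposition}

\begin{proof}
{\itshape Choosing a short vector.}
Let $1/Y_1\leq1/Y_2\leq\cdots$ be the successive minima of $\Lambda$. By \eqref{eq:qL}, the vectors shorter than a small multiple of $1/B$ span a totally isotropic space. As $\cW$ has Witt index $2$, we get $Y_3\ll B$. So the configuration represents $\lessapprox Y_1(1+Y_2)$ pairs.

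If $Y_2\leq Y_1^{1/2}$, let $e$ be a shortest vector. Otherwise, let $e',e''$ attain the first two minima, and let $v$ represent our pair. By \eqref{eq:qL}, the isotropic vector $v$ is orthogonal to $e'$ and $e''$. Hence it lies in their span. So the discriminant is a nonzero sextic form on this span, and we let $e$ be a nondegenerate vector $e''+re'$ with $0\leq r\leq6$.

In both cases $e$ is isotropic. Multiply it by an integer of size $B^{O(1)}$ which clears the denominators of $\theta$ and $\theta/\kappa$. Then \eqref{eq:sym} shows that, at each $p$, the form of $\Pi(e)$ with index $3-j(p)$ is integral. The form with index $j(p)$ becomes integral after the shear occurring in the definition of $\Lambda$. By the Chinese remainder theorem we obtain integral forms $F_1,F_2$ as in Lemma \ref{lem:mult}. We also obtain a power of two $Y\gtrapprox Y_0^{1/2}$ such that:
\begin{quote}
$\|e\|\leq1/Y$, and the configuration represents $\lessapprox Y^3$ pairs. If $e$ is degenerate, it represents $\lessapprox Y^{3/2}$ pairs.
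\end{quote}
The operator norms of $u_1$ and of a shear of $e_1$ are $\lessapprox t^{-2}$ and $\leq1/Y$. Using \eqref{eq:sym}, we find that
\begin{equation}\label{eq:sizes}
|\Disc F_1|\lessapprox\frac X{Y^6},\qquad |P(F_j)|^{1/2},\ |U(F_j)|^{1/3}\lessapprox R_j,\qquad\text{where } R_1=\frac T{tY},\ R_2=\frac{Tt}Y.
\end{equation}
By Lemma \ref{lem:inv}(b), the $P(F_j)$ and $U(F_j)$ are not all zero. Hence $Y\leq T^{O(1)}$.

By Lemma \ref{lem:inv}(b) again, $(F_1,F_2)$ determines $(u,e)$ up to $\GL_3(k)$-conjugacy. Such a conjugation respects the spaces $\fh$, since $u$ and $e$ are self-adjoint generators of $M_3(k)$. So it suffices to count $(F_1,F_2)$ modulo integral shears, with weight $(s_1s_2\Theta)^{[k:\Q]}$, and multiply by $Y^3$ or $Y^{3/2}$. In case (b) this weight is $\lessapprox1$.

\medskip
{\itshape Those $e$ with $\Disc F_1\neq0$.}
Write a nonzero discriminant as $D_0i^2$, with $D_0$ fundamental. By class field theory, there are $\ll i^\epsilon h_3(D_0)$ \'etale cubic algebras containing an order of this discriminant. Each has $\ll l^{1/3+\epsilon}$ orders of index $l$ \cite[Section 6]{DW}. Multiplying a form by $c$ multiplies the index by $c^2$. So the $\GL_2(\Z)$-classes of discriminant $D_0i^2$, weighted by content, number $\ll i^{1/2+\epsilon}h_3(D_0)$. By Cauchy--Schwarz and \eqref{eq:nu}, the pairs of classes with $|\Disc F_1|\asymp D$, weighted by $s_1s_2$, number $\lessapprox D^\nu$.

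Within one class, the forms modulo integral shears correspond, boundedly-to-one, to primitive vectors $\bv$ of size $T^{O(1)}$ with $|F_j(\bv)|\leq BA_j$. This region is covered by $O(\log T)$ centrally symmetric parallelograms of area $\lessapprox A_j^{2/3}D^{-1/6}$, as one sees by moving $F_j$ to a multiple of $f_0$. A parallelogram of this kind contains $O(1+\text{area})$ primitive vectors. Also
\[
(1+A_1^{2/3}D^{-1/6})(1+A_2^{2/3}D^{-1/6})\lessapprox t^2(X/D)^{1/3}.
\]
Summing over powers of two $D\lessapprox X/Y^6$, the contribution is
\[
\lessapprox Y^3\sum_DD^\nu\Big(\frac X{Y^6D}\Big)^{5/12}t^2\Big(\frac XD\Big)^{1/3}
\lessapprox t^2Y^5\Big(\frac X{Y^6}\Big)^\nu\leq\frac{t^2X^\nu}Y.
\]

\medskip
{\itshape Those $e$ with $\Disc F_1=0$.}
Each $F_j$ has the shape $(\alpha x+\alpha'y)^2(\mu x+\mu'y)$ with $\gcd(\alpha,\alpha')=1$. Its leading coefficient is $\alpha^2\mu$, and $P=\alpha^2r^2$ with $r=\alpha\mu'-\alpha'\mu$. At least one of the two forms has $r\neq0$.

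Given $\alpha,\mu,r$ and the content $c$, there are at most $\gcd(\mu,r)/c$ choices of $\alpha'\bmod\alpha$. So the forms $F_j$ with $r\neq0$, weighted by content, number $\lessapprox A_jR_j$. They exist only if $R_j\gtrapprox1$.

The forms with $r=0$ are $c(\alpha x+\alpha'y)^3$. They number $\lessapprox A_j$. Weighted by $\pow(c)$, they number $\lessapprox A_j^{3/2}$. The further weight $\Theta\leq A_1/|a_1|$ does not affect these bounds, as we see by splitting $|a_1|$ into dyadic ranges.

In case (a) the contribution is therefore
\[
\lessapprox Y^{3/2}\big(A_1A_2R_1R_2+A_1^{3/2}A_2R_2+A_2^{3/2}A_1R_1\big).
\]
The first term is $XY^{-1/2}$. The second occurs only for $Y\lessapprox Tt$, and the third only for $Y\lessapprox T/t$. Both are then $\lessapprox X$. In case (b), $A_j^{3/2}$ is replaced by $A_j$, and these two terms are $\lessapprox T^{7/2}$. Summing over $Y$ completes the proof.
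\end{proof}

\section{Closing the induction}\label{sec:ind}

Heath-Brown and Pierce \cite{HBP} proved \eqref{eq:nu} for $\nu>23/18$. We need it for $\nu$ close to $1$.

\begin{proposition}\label{prop:nu}
The bound \eqref{eq:nu} holds for every $\nu>1$.
\end{proposition}

\begin{proof}
It holds for $\nu=3$. Assuming it for some $\nu>1$, we will prove it for every exponent above $\nu-(\nu-1)/6$. Iteration then gives the result.

By Scholz's theorem, it suffices to bound the number of pairs of cubic fields with discriminants $D$ and $D^*$, where $|D|\asymp X=T^4$. Label them $K_1,K_2$ so that the shape of $K_1$ has the shorter first minimum, and let this minimum be $\asymp1/t$. We may fix a power of two $t\geq1$. Write $\Disc K_j=n_jm$ with $\{n_1,n_2\}=\{1,-3\}$, and put $\kappa=n_2/n_1$. Then $k=\Q$. Let $L=T^\epsilon$, and let $B$ be a large fixed power of $L$.

\medskip
{\itshape Choosing the forms.}
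Let $f_1$ be a form of $K_1$ whose first basis vector is shortest. Then $1\leq|f_1(1,0)|\ll A_1$.

Fix a form $f$ of $K_2$. We seek primitive vectors $\bv$, of length $\asymp Lt$ in its shape, such that:
\begin{itemize}
\item $|f(\bv)|\asymp L^3A_2$;
\item $f(\bv)$ is not divisible by $3$, by $4$, or by any prime $p\geq5$ dividing $f_1(1,0)$;
\item $n_1f(\bv)/n_2f_1(1,0)$ is not a cube in $\Q_{13}$.
\end{itemize}
There are $\gg t^2$ of them. Indeed, the first condition holds on a disc of radius $\asymp Lt$. The second minimum of the shape is $\ll t$, so this disc contains $\gg t^2$ disjoint boxes of side $\asymp L$ with respect to a reduced basis. The conditions at $2$, $3$ and $13$ hold on some residue class modulo $156$. At $13$ this is because, by Weil's bound, $f$ takes nonzero values in at least two cubic classes.

In each box, choose the second coordinate of $\bv$ prime to the other prime factors of $f_1(1,0)$. The first coordinate must then avoid at most three classes modulo each prime factor of an integer of size $T^{O(1)}$. This is possible by inclusion--exclusion.

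For each $\bv$, let $f_2$ be a form of $K_2$ with first basis vector $\bv$. We obtain $\gg t^2$ pairs $(F_1,F_2)=(n_2f_1,n_1f_2)$, distinct up to shear.

\medskip
{\itshape Each pair is represented.}
Take $(u,v)$ from Lemma \ref{lem:lift} and project $v$ to $\cW$. Then $\Pi(v)$ is $(F_1,F_2)$ up to shear. Choose $\sigma_j$ with
\[
F_j=a_{3-j}\det(xu_j+y\tilde v_j),\qquad \tilde v_j=v_j+\sigma_ju_j.
\]

Let $p\geq5$ and $j=j(p)$. Then $p\nmid a_{3-j}$, and $F_j$ is maximal at $p$. By \eqref{eq:sym}, the commutator $[u_j,\tilde v_j]$ has integral characteristic polynomial. Lemma \ref{lem:inv}(c), applied to a suitable basis of the pencil, gives a lattice $\cL_p$ preserved by $u_j$ and $\tilde v_j$. Suppose that $u_j^2\equiv0\pmod p$ on $\cL_p$. Then $p^2\mid\det u_j$ and $p\mid\tr(u_j^2\tilde v_j)$. These are the first two coefficients of $F_j/a_{3-j}$, so this contradicts maximality. Hence $u_j$ has a cyclic vector modulo $p$, and $\cL_p$ is free over $\Z_p[u_j]$.

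For $p=2,3$, the same lemma conjugates $(u_j,\tilde v_j)$ into a fixed compact set. Those two coefficients are not both small, so $u_j$ is cyclic throughout this set. By compactness there is a free lattice $\cL_p$ on which $\tilde v_j$ has bounded denominator.

At infinity, apply the same reasoning to $(Lt^2u_1,\ L(v_1+\sigma u_1))$. For a suitable real $\sigma$, its form $g$ lies in a fixed compact set of nondegenerate forms. Its commutator has bounded eigenvalues by \eqref{eq:sym}, because the roots of $f_2$ lie within $O((Lt)^{-2})$ of one another. We obtain a norm with $\|v\|\leq B^{O(1)}$. Enlarging $B$ rescales $u_\infty$, but it is only a normalization: Section \ref{sec:cusp} applies verbatim when the bound $\|v\|\leq B$ is replaced by $\|v\|\leq B^{O(1)}$.

\medskip
{\itshape The count.}
Put $Y_0=X^{(\nu-1)/3}$, and take $\epsilon$ small. Proposition \ref{prop:cusp}(a) treats the configurations having a nonzero vector of length at most $1/Y_0$. Every other configuration represents $\lessapprox Y_0^2$ pairs.

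Given $a_1,a_2$, the matrix $u$ is unique up to conjugacy, and we may count configurations modulo $E^\times$, where $E=\Q[u]$. The ideles of $E$ act transitively on them. Let $h_E,R_E,d_E$ be the class number, regulator and discriminant of $E$. Packing as in Lemma \ref{lem:mult}, we find that the number of configurations is
\[
\lessapprox\frac{h_ER_E}{|\det u_\infty|}\prod_p\big[\cO_E\otimes\Z_p:\Z_p[u_{j(p)}]\big]
\lessapprox\frac{A_1}{|a_1|}\prod_p|\det u_{j(p)}|_p^{-1}
\lessapprox A_1A_2.
\]
Here we used $h_ER_E\ll|d_E|^{1/2+\epsilon}$. Summing over $a_1,a_2$ gives $\lessapprox(A_1A_2)^2=X$ configurations.

Dividing by $t^2$, the number of pairs of fields is $\lessapprox XY_0^2+X^\nu Y_0^{-1/2}$. This is the required improvement.
\end{proof}

\section{Equidistribution and the mean value formula}\label{sec:equi}

Over $\R$, each $\fh_a$ is conjugate to one of two fixed spaces, according to the sign of $\theta^2$. We make this identification and fix a Euclidean norm. For a lattice $\Lambda'\subset\fh$ and $h\in H(\A)$, put
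\[
\Lambda'(h)=h_\infty^{-1}\big(\fh\cap h_f(\Lambda'\otimes\widehat\Z)\big).
\]
Let $\Xi_Y\subset H(\Q)\backslash H(\A)$ be the set on which $\Lambda_0(h)$ has no nonzero vector shorter than $1/Y$. Let
\[
\omega_\cZ=\frac{du\,dv}{dq(u)\,dq(v)\,d\tr(uv)},
\]
with $du,dv$ normalized by $\Lambda_0$.

\begin{proposition}\label{prop:equi}
Suppose that $\pow(a)$ and the height of $\kappa$ are at most $B$. Let $\Phi=\Phi_\infty\Phi_f\geq0$ be a function on $\cZ(\A)$ with the following properties.
\begin{itemize}
\item $\Phi_\infty$ vanishes on linearly dependent pairs. It extends to a function supported in the ball of radius $B$ whose derivatives of order $l$ are $O_l(B^{l+1})$.
\item $\Phi_f$ is a sum of at most $B$ functions, each bounded by $B$ and invariant under $\GL_2(\widehat\Z)$. For each of them there is an integer $Q\leq B$ such that it is supported on $Q^{-1}(\Lambda_0\otimes\widehat\Z)^2$ and depends only on $\bu\bmod Q$.
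\end{itemize}
Then, for $Y\geq2$, the invariant probability measure $dh$, and an absolute $c>0$,
\[
\int_{\Xi_Y}\sum_{\bu\in\cZ(\Q)}\Phi(h^{-1}\bu)\,dh\leq\int_{\cZ(\A)}\Phi\,|\omega_\cZ|+O\big((BY)^{O(1)}|a|^{-c}\big).
\]
\end{proposition}

Put $G=\SL_8(\R)^2$ and $\Gamma=\SL_8(\Z)^2$. We use the following case of \cite[Theorem 1.3]{EMV}.

\begin{theorem}[Einsiedler--Margulis--Venkatesh]\label{thm:emv}
Let $H_0\subset G$ be connected and semisimple without compact factors, and suppose that its Lie algebra has trivial centralizer. There are $c_0,l,V_0>0$ with the following property. For each closed orbit $xH_0\subset\Gamma\backslash G$ and each $V\geq V_0$, there is a subgroup $G_1\supseteq H_0$ such that $xG_1$ is closed of volume at most $V$, and
\[
|\mu_{xH_0}(F)-\mu_{xG_1}(F)|\leq V^{-c_0}\mathcal S_l(F)\qquad\text{for all }F\in C_c^\infty(\Gamma\backslash G).
\]
Here $\mu$ denotes the invariant probability measure, and $\mathcal S_l$ is a Sobolev norm of degree $l$.
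\end{theorem}

As is also shown in \cite{EMV}, there are only finitely many possible $G_1$, and a fixed compact set carries at least nine tenths of each of these measures.

\medskip
{\bf Proof of Proposition \ref{prop:equi}:}
We may assume that $B$ is less than a small power of $|a|$, since otherwise the bound is trivial.

Each summand of $\Phi_f$ depends only on the subgroup of $Q^{-1}\Lambda_0/Q\Lambda_0$ generated by $u$ and $v$. By M\"obius inversion on subgroups, $\Phi_f$ is a combination of $B^{O(1)}$ characteristic functions of sets $(\Lambda'\otimes\widehat\Z)^2$. The coefficients have size $B^{O(1)}$, and $Q\Lambda_0\subseteq\Lambda'\subseteq Q^{-1}\Lambda_0$.

Fix $\Lambda'$ and $h$. After rescaling by factors $B^{\pm O(1)}$, the pair $(\Lambda_0(h),\Lambda'(h))$ is a point $x\in\Gamma\backslash G$. Embed $H_0=H(\R)$ and $G_0=\SO(q)(\R)^\circ$ diagonally in $G$. Both have closed orbits through $x$. The group $H_0$ is $\SL_3(\R)$ or $\mathrm{PU}(2,1)$, acting absolutely irreducibly, so Theorem \ref{thm:emv} applies.

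No Lie algebra lies strictly between those of $H_0$ and $G_0$. Indeed, the complement of $\mathfrak{sl}_3$ in $\mathfrak{so}_8$ is the sum of $\mathrm{Sym}^3$ and its dual. An intermediate algebra acts irreducibly, so it is reductive, and it must contain both or neither.

\medskip
{\itshape The orbit $xH_0$ is large.}
Let $p\geq5$ divide $a$ exactly once, with $\kappa$ a unit at $p$. By \eqref{eq:q}, the singular locus of the cubic form $a\det$ modulo $p$ is $\{c_1=0\}$. So the stabilizer of $\Lambda_0$ in $H(\Q_p)$ preserves the sublattice $\Lambda_1=\{c_1\equiv0\bmod p\}$.

The compact torus of matrices $\diag(\lambda^{-2},\lambda,\lambda)$ in the simply connected cover of $H$ also preserves $\Lambda_1$. Such a matrix preserves $\Lambda_0$ only if $\lambda^6\equiv1\pmod p$. By strong approximation, the stabilizer of $x$ in $H_0$ therefore has index at least $\prod_p(p-1)/6$ in another lattice of $H_0$. Covolumes of lattices in $H_0$ are bounded below, by the Kazhdan--Margulis theorem. Hence $\Vol(xH_0)>V:=|a|^{1/4}$.

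\medskip
{\itshape The orbit $xG_0$ is isolated.}
In a fixed compact set, choose bounded bases of the two lattices, locally continuously. Consider the Gram matrix of $q$ in the first basis, and the transition matrix between the two bases. These determine the local $G_0$-orbit. Along $xG_0$, they lie in a discrete set with spacing $B^{-O(1)}$. The same holds along the orbit of the normalizer of $G_0$, which consists of the $(g,\pm g)$ with $q\circ g=\pm q$. So in the compact set, this last orbit consists of $B^{O(1)}$ sheets, separated by distances $B^{-O(1)}$.

Apply Theorem \ref{thm:emv} with our $V$. We claim that $xG_1=xG_0$. By volume, $G_1$ has larger dimension than $H_0$. Let $F\geq0$ vanish on $xG_0$, and equal $1$ on the fixed compact set outside the $\rho$-neighborhood of $xG_0$, where $\rho=B^{-O(1)}$ is sufficiently small. We may arrange that $\mathcal S_l(F)\leq B^{O(1)}$.

If the Lie algebra of $G_1$ contains a vector transverse to $G_0$, then flowing along it shows that this neighborhood has $\mu_{xG_1}$-measure $\ll\rho B^{O(1)}$ in the compact set. If instead $G_1^\circ=G_0$ and $xG_1\neq xG_0$, then the other components of $xG_1$ avoid the neighborhood there. In both cases $\mu_{xG_1}(F)\gg1$, while $\mu_{xH_0}(F)=0$. This contradiction proves the claim.

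\medskip
{\itshape Conclusion.}
Extend $\Phi_\infty$ so that it is supported within distance $B^{-O(1)}$ of $\cZ(\R)$. On $xG_0$ it then detects only pairs of lattice vectors lying exactly on $\cZ$. Let $\psi_Y$ be a smooth cutoff in the first lattice, with values in $[0,1]$. We take it to equal $1$ when the first minimum is at least $1/Y$, and to vanish when the first minimum is at most $1/2Y$.

Multiply $\psi_Y$ by the sum of $\Phi_\infty$ over pairs of vectors in the second lattice. On $xG_0$, this product agrees with a compactly supported function of Sobolev norm $(BY)^{O(1)}$. So we may replace its $H_0$-average by its $G_0$-average, with error $(BY)^{O(1)}V^{-c_0}$. By strong approximation, the $G_0$-average is an average over $\Spin(q)(\Q)\backslash\Spin(q)(\A)$.

Now sum over $\Lambda'$. As $\Phi\geq0$, we may then drop $\psi_Y$. By Witt's theorem, $\Spin(q)$ acts transitively on the independent pairs in $\cZ$, over $\Q$ and adelically. The stabilizer is the semidirect product of an isotropic $\Spin_4$ with a unipotent group. Both $\Spin(q)$ and the stabilizer have Tamagawa number $1$. So Weil's mean value formula \cite{Weil} bounds the average by $\int\Phi\,|\omega_\cZ|$, for each $h$. Integrating over $h$ finishes the proof. $\Box$

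\section{Application of equidistribution: Proof of Proposition \ref{prop:corr}}\label{sec:corr}

Let $\kappa=n_2/n_1$ and $T=M^{1/4}$. In this section $B$ denotes a quantity $M^{O(\delta)}$, with an absolute constant in the exponent, which may increase from line to line. It absorbs all constants depending on $s$ and $\delta$. The Tamagawa number of $H$ is $\tau$, by Ono's formula \cite{Ono}.

The sum to be bounded is at most $\sum\phi(f_1)\phi(f_2)w(m)$, taken over forms $f_j$ of good fields with $\Disc f_j=n_jm$ and $m\in\cM'$. Fix $a=f_1(1,0)$. Then $T/B\leq|a|\leq BT$ and $\pow(a)\leq B$.

Let $\cY$ be the variety of $\by=(P,U,f_2)$ with
\[
4P^3-U^2=27a^2n_1m,\qquad \Disc f_2=n_2m\neq0,
\]
and let $\pi$ be the $H$-torsor over $\cY$ defined by \eqref{eq:lift}. By the first property of $\phi$, the contribution of $a$ is
\[
\sum_\by\psi(\by),\qquad \psi(\by)=w(m)\phi(f_2)\int_\R\phi\big((f_1)_\sigma\big)\,d\sigma.
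\]
The sum is over the points $\by\in\cY(\Q)$ which arise from pairs as above. We call these points {\itshape good}. Each has a rational lift, by Lemma \ref{lem:lift}.

\medskip
{\itshape Measures.}
Put
\[
\omega_\cY=dm\wedge\frac{df_2}{d\Disc f_2}\wedge\frac{dP\,dU}{d(4P^3-U^2)}.
\]
The last factor is the quotient of $db\,dc\,dd/d\Disc f_1$ by the measure $d\sigma$ on shears.

The quotient $\omega_\cZ/\pi^*\omega_\cY$ is a Haar form on $H$ multiplied by a unit on $\cY$. The affine closure of $\cY$ is normal, and $m=0$ is a reduced irreducible divisor on it. So this unit is a constant times a power of $m$. Both $\omega_\cZ$ and $\pi^*\omega_\cY$ have degree $10$ in $\bu$, and so the unit is constant. Thus $\omega_H=\omega_\cZ/\pi^*\omega_\cY$ is a rational Haar form, and it defines the Tamagawa measure.

The same calculation in $\mathfrak{sl}_3$ shows that $\omega_H$ differs from the standard integral form by an absolute constant and bounded powers of $a,n_1,n_2$. We write $\pi_*$ for integration over the fibers with respect to $\omega_H$. Then $\int\Phi\,|\omega_\cZ|=\int\pi_*\Phi\,|\omega_\cY|$ at every place.

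Let $\Omega_p\subset\cY(\Q_p)$ be the set of points which come from forms $f_1,f_2$ over $\Z_p$ with $m\in\cM_p$. With $\mu_p(a)$ and $I(a)$ defined using $n=n_1$, we have
\begin{equation}\label{eq:vols}
\Vol(\Omega_p)\leq\varrho_p|n_1|_p^{-1}\mu_p(a),\qquad
\int_{\cY(\R)}\psi\,|\omega_\cY|\leq\frac{(1+\eta)\varrho_\infty}{|n_1|}\int\phi\,w\,db\,dc\,dd.
\end{equation}

Let $\cS$ consist of the primes dividing $n_1n_2\pow(a)$ and the primes up to $p_0$. Here $p_0$ is the larger of $\eta^{-1}$ and a large absolute constant. We now choose a test function at each place.

\medskip
{\itshape The infinite place.}
After scaling $\bu$ by a factor $B^{\pm O(1)}$, the support of $\psi$ corresponds to a compact set of nondegenerate invariants, depending only on $\phi$ and $\eta$. The map $\pi$ is a surjective submersion on real points. Using a fixed partition of unity, we find $\Phi_\infty\geq0$ with $\pi_*\Phi_\infty=\psi$. Up to a factor $B^{\pm O(1)}$, the measure $|\omega_H|$ is $|a|^{-3}$ times a fixed Haar measure on $H(\R)$. Hence $T^{-3}\Phi_\infty$ satisfies the hypothesis of Proposition \ref{prop:equi}.

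\medskip
{\itshape Primes in $\cS$.}
Put $R_p=p^{1+v_p(an_1n_2)}$, so that $\prod_{p\in\cS}R_p\leq B$. We claim that if a point of $\Omega_p$ has a lift, then it has one with coordinates of absolute value at most $R_p^{C_0}$, for an absolute $C_0$.

By Lemma \ref{lem:inv}(c), the matrices $R_p^{O(1)}u$ and $R_p^{O(1)}v$ preserve a lattice. If $\theta\in\Q_p$, conjugate this lattice to the standard one.

Otherwise, choose a stable lattice $\cL$ which is maximal subject to $\cL\subseteq\cL^\vee$, and let $\varpi$ be a uniformizer. Then $\varpi\cL^\vee\subseteq\cL$. Indeed, if $l\geq2$ were least with $\varpi^l\cL^\vee\subseteq\cL$, then $\cL+\varpi^{l-1}\cL^\vee$ would be a larger choice. So $\cL$ has index $p^{O(1)}$ in a maximal integral Hermitian lattice. All such lattices are isometric \cite{Shi}, and one of them lies within a factor $R_p^{O(1)}$ of the standard lattice. The claim follows.

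For $|\bu|\leq R_p^{C_0}$ with $\pi(\bu)\in\Omega_p$, define
\[
\Phi_p(\bu)=\Vol\{h\in H(\Q_p):|h\bu|\leq R_p^{C_0}\}^{-1},
\]
and put $\Phi_p=0$ elsewhere. Then $\pi_*\Phi_p$ is the characteristic function of the points of $\Omega_p$ which lift. Also $\Phi_p$ is $\GL_2(\Z_p)$-invariant.

The function $\Disc g$ vanishes wherever $u,v$ fail to generate $M_3$. So, by the Nullstellensatz, the short words in $u,v$ span a lattice containing $R_p^{O(1)}M_3(\cO_p)$. Thus every $h$ in the definition has norm $R_p^{O(1)}$. It follows that $\Phi_p$ depends only on $\bu$ modulo $R_p^{O(1)}$. It is also bounded by $R_p^{O(1)}$.

\medskip
{\itshape Primes outside $\cS$.}
Let $\Phi_p$ be $(1-2p^{-2})^{-1}$ times the characteristic function of $\cZ(\Z_p)$. Here $q$ is unimodular, and counting isotropic vectors gives $\Vol\cZ(\Z_p)=1+O(p^{-2})$. The subset on which $p\mid m$ has volume $O(1/p)$. We claim that $\pi_*\Phi_p\geq1$ at every good point, and that
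\begin{equation}\label{eq:sievevol}
\Vol\{\bu\in\cZ(\Z_p):p\nmid m\}\leq\mu_p(a)\qquad(p\leq z).
\end{equation}

First let $p\nmid a$. At a point of $\Omega_p$ the form $g$ is not a cube modulo $p$. By Lemma \ref{lem:inv}(c), a lift preserves a lattice $\cL$. This lattice is unique up to scalars, because $(u,v)$ is absolutely irreducible modulo $p$. If $p$ is inert in $k$, it follows that $\cL^\vee=p^l\cL$. Taking determinants shows that $l$ is even, so we may assume that $\cL$ is self-dual.

In both cases, then, the integral points of the fiber form a single $H(\Z_p)$-orbit. Its volume is $p^{-8}|H(\F_p)|$, which lies between $1-2p^{-2}$ and $1$. Both claims follow.

Now let $p\mid a$. Good points have $p\nmid P$. This follows from \eqref{eq:good} if $p>z$, and from $p\nmid m$ if $p\leq z$. By Hensel's lemma, $(U/2P,f_2)$ are coordinates on the integral points with $p\nmid P$, and $|\omega_\cY|$ is Haar measure in these coordinates. By \eqref{eq:q} and \eqref{eq:comm}, the reduction of $\pi$ modulo $p$ is given by
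\[
U/2P=3\theta^2c_1(u)\wedge c_1(v),\qquad f_2=\kappa\theta^2\,(c_1\wedge Sc_1)(xu+yv).
\]
This map is smooth where $c_1(u)\wedge c_1(v)\neq0$, and we can count its fibers. There are $|\SL_2(\F_p)|$ choices of $c_1(u),c_1(v)$. Then $f_2$ imposes four independent linear conditions on $S(u),S(v)$. The coordinates $\zeta(u),\zeta(v)$ are free. Finally, the equations of $\cZ$ impose three independent linear conditions on $c_2(u),c_2(v)$.

So each fiber has $p^5|\SL_2(\F_p)|$ points, and has volume $1-p^{-2}$. This proves the first claim. If $c_1(u)\wedge c_1(v)\equiv0$, then $f_2$ has a repeated factor modulo $p$. Hence the volume in \eqref{eq:sievevol} is $(1-p^{-1})^2(1-p^{-2})^2$, while $\mu_p(a)=(1-p^{-1})^2$.

\medskip
{\itshape The main term.}
Let $\lambda_\ell$ be the upper bound sieve weights for the primes $p\leq z$ outside $\cS$, and put
\[
\Phi=\Phi_\infty\prod_p\Phi_p\cdot\sum_{\ell\mid m}\lambda_\ell\ \geq0.
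\]
Then $\pi_*\Phi\geq\psi$ at every good point. The fundamental lemma, \eqref{eq:vols}, \eqref{eq:sievevol} and the product formula give
\[
\int_{\cZ(\A)}\Phi\,|\omega_\cZ|\leq(1+O(\eta))\,\Nb(n_2m)\,I(a).
\]
Call a good point, with rational lift $\bu$, {\itshape cuspidal} if $\Phi(h^{-1}\bu)\neq0$ for some $h\in H(\A)$ whose class lies outside $\Xi_Y$. The rational lifts of a point form one free $H(\Q)$-orbit. So unfolding and Proposition \ref{prop:equi} bound the sum of $\psi$ over the other good points by
\[
(\tau+O(\eta))\,\Nb(n_2m)\,I(a)+O\big(BY^{O(1)}T^{3-c}\big).
\]
By \eqref{eq:Ia}, the sum over $a$ gives the required main term, with error $O(BY^{O(1)}T^{4-c})$.

\medskip
{\itshape The cuspidal points.}
Let $Y$ exceed a large power of $B$. Given a cuspidal point, choose $\bu$ and $h$ as in the definition. Let $e\in\fh$ correspond to a nonzero vector of $\Lambda_0(h)$ shorter than $1/Y$.

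A prime $p>J$ divides at most three of the values $f_2(1,0),\dots,f_2(1,J)$. So for some $j\leq J$ we have $\gcd(a,f_2(1,j))\ll\pow(a)|a|^{3/J}\leq B$. Replace $u$ by $u+jv$, change $f_2$ accordingly, and put $(F_1,F_2)=(n_2f_1,n_1f_2)$.

The leading coefficients $a_1,a_2$ have absolute values between $T/B$ and $BT$. By \eqref{eq:good}, their powerful parts are at most $B$, as is their greatest common divisor. In particular $\gamma=a_2/a_1$ is not a cube.

The number $\tr(ue)$ has denominator at most $B$ and size at most $B/Y$, so it vanishes. We claim that $e\notin\Q u$. If $e=\lambda u$, then $0<|\lambda|\leq B/Y$. But $\lambda^3a_2=a_1\det e$ has denominator at most $B$, and $\pow(a_2)\leq B$. So $\lambda$ has denominator at most $B$, a contradiction. Thus $e$ has a nonzero projection to $\cW$.

We now build a configuration with $t=1$, in which the projections of both $v$ and $e$ are controlled. Let $\cS'$ consist of $\cS$ and the primes dividing $\pow(a_2)\gcd(a_1,a_2)$. At each place, conjugate first by the component of $h^{-1}$.
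\begin{itemize}
\item If $p\notin\cS'$ and $p\nmid a$, take $\cL_p=\cO_p^3$. It is preserved by $u,v,e$, and also by $u^{-1}$ if $p\nmid a_2$. It is free over $\cO_p[u_{j(p)}]$, since $p^2\nmid\det u$.
\item If $p\notin\cS'$ and $p\mid a$, then $\diag(a,1,1)u\in\GL_3(\cO_p)$. So $u^{-1}$ is integral, with determinant of valuation one. By \eqref{eq:comm}, the matrix $u^{-1}(\theta[u,e]+\beta/a)$ is integral, and similarly for $v$. By the formula for $\iota$, we may take $\cL_p=u^{-1}\cO_p^3$.
\item At $p\in\cS'$ and at infinity, $u^{\pm1}$ and $v$ are bounded by quantities whose product is at most $B$. The same is true of $e$, with an extra factor $1/Y$ at infinity. The eigenvalues of $u$ are the three cube roots of $\gamma$. So there is a cyclic vector giving a basis whose distortion is polynomial in these quantities.
\end{itemize}
This configuration represents $(F_1,F_2)$, and its lattice has a nonzero vector of length at most $B/Y$.

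The pair $(F_1,F_2)$ determines both fields, so it arises from $O_s(1)$ good points, and $\psi\ll_s1$. By Propositions \ref{prop:cusp}(b) and \ref{prop:nu}, the cuspidal points for all $a$ together contribute
\[
O\big(BT^4Y^{-1/4}+BT^{7/2}\big).
\]

Finally, choose $Y=T^{c_1}$, with $c_1>0$ a small absolute constant. All our errors are then $O(M^{1-c_2+O(\delta)})$, for an absolute $c_2>0$. Since $|\cM'|\geq M^{1-o(1)}$, they are $O(\eta|\cM'|)$ once $\delta$ is small enough. This proves Proposition \ref{prop:corr}, and with it Theorem \ref{thm:bil}. $\Box$

\section{Conclusion of the proofs of Theorems \ref{thm:np}--\ref{thm:mob}}\label{sec:end}

{\itshape Theorems \ref{thm:np} and \ref{thm:rel}.}
Let $\cN$ be any finite set of at least $\eta^{-3}$ fundamental discriminants other than $1$ and $-4$. Take $\cM$ to consist of positive integers, take $z=M^{1/s}$, and let $\beta_n(m)$ be the characteristic function of the condition $(\frac m{|n|})=-1$. For a prime $p\equiv1\pmod4$, this condition says that $p$ is inert in $\Q(\sqrt n)$. It holds for half of such primes.

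We have $|\cM|\ll sM/\log M$. Restricting the outer sum in Theorem \ref{thm:bil} to primes, we get
\[
\sum_{n\in\cN}\ \sum_{\substack{p\in\cM\\ p\text{ inert in }\Q(\sqrt n)}}\min\big(N(np),\eta^{-1}\big)
\geq\Big(\frac1{24}-O(s\eta^{1/2})-o(1)\Big)|\cN|\frac M{\log M}.
\]
Fix an absolute $s$ for which the term $O(s\eta^{1/2})$ is at most $\frac1{48}$. Then for every large $M$, some $n\in\cN$ has $N(np)>0$ for $\gg M/\log M$ of these primes. Some $n$ must do so for arbitrarily large $M$. Hence the $n$ for which these primes have density zero number at most $C=\eta^{-3}+2$. This proves Theorem \ref{thm:np}.

For any other $n$, let $F=\Q(\sqrt n)$. Let $K$ be a cubic field of discriminant $np$, with $p\equiv1\pmod 4$ inert in $F$. At each ramified prime $\ell$ we have $K\otimes\Q_\ell=\Q_\ell\times\Q_\ell(\sqrt{np})$. Moreover $F(\sqrt{np})=F(\sqrt p)$ has relative discriminant $p\cO_F$. So $KF/F$ has relative discriminant $p\cO_F$, which is prime. This proves Theorem \ref{thm:rel}. $\Box$

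\medskip
For the other two theorems, put $z=X^{1/2s}$. Each fundamental discriminant factors uniquely as $D=nm$, where $n,m$ are fundamental, $n$ is $z$-smooth, and $m$ has no prime factor $\leq z$.

Let $\mathcal A$ be a set of such $n$ with $|n|\leq X^{\delta/2}$. Suppose that each interval $[(1+\eta)^i,(1+\eta)^{i+1})$ contains $|n|$ for either none, or at least $\eta^{-3}$, of the $n\in\mathcal A$. Then for any $|\alpha_m|,|\beta_n|\leq1$,
\begin{equation}\label{eq:hyp}
\sum_{\substack{n\in\mathcal A,\ m\\0<\pm nm\leq X}}\alpha_m\beta_n\big(N(nm)-\Nb(nm)\big)\ll\eta^{1/2}\frac X{\log z}\sum_{n\in\mathcal A}\frac1{|n|}.
\end{equation}
To see this, apply Theorem \ref{thm:bil} to each interval of $n$ and each dyadic range of $|m|\geq X^{1/2}$. The smaller $m$ contribute $O(X^{3/4})$. The condition $|nm|\leq X$ depends on $n$ only when $m$ lies in an interval of relative length $\eta$. Such $m$ contribute an acceptable amount, by the upper bound sieve.

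\medskip
{\itshape Theorem \ref{thm:exact}.}
Let $\mathcal A$ consist of the $n$ with exactly $r-1$ prime factors and $n_0\leq|n|\leq z$. Here $n_0$ is large in terms of $s$ and $r$, and both endpoints are rounded down to powers of $1+\eta$. Let $\alpha_m$ detect that $|m|$ is prime. The right side of \eqref{eq:hyp} is then
\[
O\big(s\eta^{1/2}X(\log\log X)^{r-1}/\log X\big).
\]

Consider any other $D$ with $r$ prime factors and $|D|\geq X^{1/2}$. Either it is a bounded multiple of a prime, or it has at least two prime factors exceeding $z^{1/r}$. Apply the upper bound sieve with the $z^{1/r}$-smooth part of $D$ held fixed. It shows that these $D$ contribute $O_{r,s}(X(\log\log X)^{r-2}/\log X)$ to $\sum(1+N(D))$.

Letting $X\to\infty$ and then $s\to\infty$, we find that $N(D)$ has mean $\Nb$ over the $D$ of each sign with exactly $r$ prime factors. The same holds for odd $D$, by the choice of $\beta_n$. By Landau's theorem, the number of odd $D$ of each sign is asymptotic to $\frac12X(\log\log X)^{r-1}/((r-1)!\log X)$. Since $\frac12(\frac16+\frac12)=\frac13$, the theorem follows. $\Box$

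\medskip
{\itshape Theorem \ref{thm:mob}.}
Let $\mathcal A$ consist of all $z$-smooth $n$ with $n_0\leq|n|\leq X^{\delta/2}$, with the endpoints rounded as before. The right side of \eqref{eq:hyp} is $O(\eta^{1/2}X)$.

By Rankin's method and the upper bound sieve, the number of $D$ with $|D|\leq X$ and $n\notin\mathcal A$ is $O(\eta^{1/2}X)$. Subtract \eqref{eq:hyp}, with $\alpha_m=\beta_n=1$, from the Davenport--Heilbronn theorem. This shows that these $D$ also carry only $O(\eta^{1/2}X)$ cubic fields.

For multiplicative $g$, take $\alpha_m=g(|m|)$ and $\beta_n=g(|n|)$. Smoothness is a condition on $m$ alone, once $z\leq X^\alpha$. In both cases the sum in Theorem \ref{thm:mob} is $O(\eta^{1/2}X)$, and we let $s\to\infty$.

Finally, a squarefree field discriminant is an odd fundamental discriminant. By the prime number theorem modulo $4$, the function $\mu(|D|)$ has mean zero on those of each sign. Hence $\sum_{|\Disc K|\leq X}\mu(|\Disc K|)=o(X)$. $\Box$

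\end{document}
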